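\documentclass[11pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb,url,hyperref}

\newtheorem*{theorems}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Marcut}{M\u{a}rcu\c{t}}

\begin{document}

\title{Deformations of compact Poisson manifolds with compact leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
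We describe all the small deformations of a class of compact Poisson
manifolds which need be neither regular nor integrable. Assume that every
symplectic leaf is compact, with finite fundamental group and compact isotropy
Lie algebra, and that its variation of symplectic areas has a kernel of
dimension at most one. We prove that deformations are unobstructed, and that
every nearby Poisson structure is, up to diffeomorphism, a gauge transform by a
leafwise closed $2$-form. In particular, the small deformations of a compact
Poisson submanifold of the dual of a compact semisimple Lie algebra are all
embedded.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $(M,\pi)$ be a compact smooth Poisson manifold without boundary. The
differential graded Lie algebra of multivector fields, with differential
$d_\pi=[\pi,-]$, controls the formal deformations of $\pi$: first order
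deformations correspond to $H^2_\pi(M)$ and obstructions lie in $H^3_\pi(M)$.
Unless $\pi$ is symplectic this complex is not elliptic. Its cohomology is
often infinite dimensional, and there is no general theory relating it to the
Poisson structures which are actually close to $\pi$.

A whole neighbourhood of $\pi$ is understood in few cases. These include
symplectic structures, by Moser's argument \cite{Moser}, generic structures on
surfaces \cite{Radko} and log-symplectic structures \cite{MOT}. A more singular
case is due to \Marcut\ \cite{Msphere}. He proved that, on the unit sphere in
the dual of a compact semisimple Lie algebra, every Poisson structure close to
the standard one is isomorphic to a multiple of it by a Casimir function.

Near a single symplectic leaf much more is known, and the results depend only
on compactness conditions on the first jet of $\pi$. Conn \cite{Conn}
linearized $\pi$ at a zero with compact semisimple isotropy. For leaves with
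such isotropy, Brahic and Vorobjev \cite{Brahic,Vorobjev} gave normal forms,
in which Casimir-valued $2$-cocycles appear. Crainic and Fernandes
\cite{CFstab} found criteria for the persistence of a compact leaf. Crainic and
\Marcut\ \cite{CM,Mrig} extended Conn's theorem to the leaves whose Lie
algebroid comes from a compact principal bundle $P$ with $H^2(P,\R)=0$, and
\Marcut\ proved that $\pi$ is rigid around such a leaf.

It is natural to ask what compactness conditions imply globally, a question
which goes back to \cite{CFrig}. The hypothesis of the rigidity theorem of
\cite{Mrig} never holds on the whole of a compact manifold of dimension at
least two \cite[Section~2.1]{Mrig}. The theory of Poisson manifolds of compact
types \cite{CFM} assumes integrability, which already fails for the spheres
above, except in the case of $\mathfrak{su}(2)$.

In this paper we answer the question under conditions which are checked on one
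leaf at a time and involve no integrability. Let $S$ be a leaf whose isotropy
Lie algebra is compact, with centre $\z$. The first jet of $\pi$ along $S$
gives a linear map
\[
\var_S\colon \z^*\longrightarrow H^2(\widetilde S,\R),
\]
where $\widetilde S$ is the universal cover. For a regular Poisson structure it
is the transverse derivative of the class of the symplectic form. We call
$(M,\pi)$ \emph{admissible} if every leaf $S$ is compact, has finite
fundamental group and compact isotropy Lie algebra, and satisfies
$\dim\ker\var_S\le 1$. If $B$ is a small $2$-form which is closed on every
leaf, we denote by $\pi^B$ the Poisson structure obtained by adding $B$ to the
symplectic forms of the leaves. Our results are the following.

\begin{theorems}[A]
Let $(M,\pi)$ be a compact admissible Poisson manifold. Every Poisson structure
sufficiently $C^\infty$-close to $\pi$ has the form $\varphi_*\pi^B$, where
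$\varphi$ is a diffeomorphism close to the identity and $B$ is a small leafwise
closed $2$-form. Two small leafwise closed forms give Poisson structures related
by a leaf preserving isotopy if and only if they are cohomologous on every leaf.
\end{theorems}

\begin{theorems}[B]
A compact admissible Poisson manifold has unobstructed deformations: every
deformation of finite order is the Taylor polynomial of a smooth path of
Poisson structures.
\end{theorems}

\begin{theorems}[C]
Let $\g$ be a compact semisimple Lie algebra and $M\subset\g^*$ a compact
Poisson submanifold, of any codimension. Every Poisson structure on $M$
sufficiently close to the induced one is isomorphic to the structure induced
on a Poisson submanifold of $\g^*$ close to $M$.
\end{theorems}

The closest earlier result is \cite{Msphere}, and we take from it the idea of
adding parameters until the rigidity theorem applies. There a single global
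parameter is enough, because the rescalings $t\pi$ of the sphere fill
$\g^*\setminus\{0\}$. In general no such global family is available. Our
parameters are gauge transformations by closed forms defined on a finite cover
of a neighbourhood of one leaf, and their number depends on the leaf. The local
results must therefore be glued, and for this we need a form of the rigidity
theorem which controls supports and all derivatives.

Section~\ref{sec.review} fixes the notation, recalls gauge transformations and
monodromy, and gives examples of admissible manifolds.

In Section~\ref{sec.models}, following \cite{CM,Mrig}, we describe the linear
models and a homotopy operator for their Poisson complex.

Section~\ref{sec.rigidity} contains the relative rigidity theorem. Its proof is
the Nash--Moser iteration of \cite{Conn,Mrig}, run with smoothing operators of
small support.

In Section~\ref{sec.extension} we introduce gauge extensions, and we show that
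they embed a neighbourhood of any admissible leaf in a linear model.

Section~\ref{sec.infinitesimal} proves Theorem~B and the second part of
Theorem~A. The first part of Theorem~A and Theorem~C are proved in
Section~\ref{sec.main}.

\section{Review of gauge transformations and monodromy}\label{sec.review}

For a bivector field $\pi$ and a $2$-form $B$ we write
$\pi^\sharp(\alpha)=\pi(\alpha,-)$ and $B^\flat(v)=B(v,-)$. If $\pi$ is
Poisson, the symplectic form $\omega$ of a leaf is normalized so that
$\omega^\flat$ is the inverse of $\pi^\sharp$ on that leaf. We have
$d_\pi X=-L_X\pi$ for every vector field $X$, and $\pi+Z$ is Poisson if and
only if
\begin{equation}\label{eq.MC}
d_\pi Z+\tfrac12[Z,Z]=0.
\end{equation}
A subset is \emph{saturated} if it is a union of leaves. A \emph{Casimir} is a
smooth function which is constant on the leaves.

Where $\Id+B^\flat\pi^\sharp$ is invertible, the \emph{gauge transform}
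$\pi^B$ is the bivector field defined by
\[
(\pi^B)^\sharp=\pi^\sharp(\Id+B^\flat\pi^\sharp)^{-1}
=(\Id+\pi^\sharp B^\flat)^{-1}\pi^\sharp ,
\]
see \cite{SW}. We have $(\pi^B)^{B'}=\pi^{B+B'}$. We denote by $\rho(B)$ the
derivative of $\pi^{tB}$ at $t=0$, so that
$\rho(B)^\sharp=-\pi^\sharp B^\flat\pi^\sharp$. Closed $2$-forms act by
automorphisms of the Courant bracket. Hence, for every bivector field $\tau$
and every closed $2$-form $\beta$,
\begin{equation}\label{eq.courant}
[\tau^\beta,\tau^\beta]=\textstyle\bigwedge^3(\Id+\tau^\sharp\beta^\flat)^{-1}\,[\tau,\tau].
\end{equation}

\begin{definition}
A $2$-form on a Poisson manifold is \emph{leafwise closed} if its pull-back to
every symplectic leaf is closed.
\end{definition}

If $B$ is leafwise closed and $\pi^B$ is defined, then $\pi^B$ is tangent to
every leaf of $\pi$ and restricts there to the inverse of the symplectic form
$\omega+B$. Thus $\pi^B$ is a Poisson structure with the same leaves as $\pi$.
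Unlike closed forms, leafwise closed forms are a module over the Casimirs.

Next, let $S$ be a leaf. The cotangent Lie algebroid restricts to a transitive
Lie algebroid $A_S=T^*M|_S$, with exact sequence
\[
0\to \g_S\to A_S\xrightarrow{\;\pi^\sharp\;} TS\to 0 .
\]
The fibre $\g$ of $\g_S$ at a base point is the \emph{isotropy Lie algebra}.
Assume that it is compact, i.e., $\g=[\g,\g]\oplus\z$ with $[\g,\g]$ compact
semisimple and $\z$ the centre. Then $\g_S/[\g_S,\g_S]$ is a flat bundle with
fibre $\z$. The curvature of a splitting of the sequence, projected to this
bundle, is a closed $2$-form. On the universal cover it gives a class in
$H^2(\widetilde S,\R)\otimes\z$ which does not depend on the splitting. We
regard this class as a $\pi_1(S)$-equivariant linear map
\[
\var_S\colon\z^*\to H^2(\widetilde S,\R).
\]

\begin{definition}
The \emph{defect} of $S$ is the dimension of $\ker\var_S$. The leaf $S$ is
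\emph{admissible} if it is compact, $\pi_1(S)$ is finite, $\g$ is compact and
the defect is at most one. A Poisson manifold is \emph{admissible} if all its
leaves are.
\end{definition}

The simply connected group of $\g$ is $H\times\z$, with $H$ compact semisimple.
We shall use the following facts from \cite{CFlie,CFpoisson}; see also
\cite[Sections~1 and~2]{CM}.

\begin{theorem}\label{thm.monodromy}
There is a homomorphism $\partial\colon\pi_2(S)\to H\times\z$, with values in
the centre, whose second component is, up to sign, the transpose of $\var_S$
under the identification $\pi_2(S)=H_2(\widetilde S,\mathbb Z)$.

If the image of $\partial$ is discrete, then $A_S$ is the Atiyah algebroid
$TP_1/G_1$ of a principal $G_1$-bundle $P_1\to S$, with $P_1$ connected and
simply connected. Moreover $\pi_0(G_1)=\pi_1(S)$, $\pi_2(P_1)=\ker\partial$,
and the identity component of $G_1$ is $(H\times\z)/\operatorname{Im}\partial$.
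\end{theorem}

The formula for the second component is the curvature formula for monodromy
of \cite{CFlie}, applied to the quotient $A_S/[\g_S,\g_S]$.

\begin{example}\label{ex.linear}
Let $\g$ be compact semisimple, with simply connected group $G$. The leaves of
$\g^*$ are the coadjoint orbits $G/G_x$, which are compact and simply connected.
Here $P_1=G$, and $G_1=G_x$ is compact. Therefore the image of $\partial$ spans
the centre of the isotropy Lie algebra, and every leaf is admissible with
defect zero.
\end{example}

\begin{example}\label{ex.sub}
Let $M$ be a closed Poisson submanifold of $M'$ and $S\subset M$ a leaf. The
restriction $T^*M'|_S\to T^*M|_S$ is a surjective morphism of Lie algebroids.
So the isotropy Lie algebra in $M$ is a quotient of the one in $M'$, and the
variation in $M$ is the restriction of the variation in $M'$ to a subspace.
Hence $M$ is admissible if $M'$ is. This applies to every closed invariant
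submanifold of $\g^*$, for instance to every regular level set of a family of
invariant functions.
\end{example}

\begin{example}
A symplectic fibration over the circle, with compact simply connected fibre, is
admissible, since $\dim\z=1$. Defects add under products. Thus the product of
an admissible manifold with any number of admissible manifolds of defect zero
is admissible. In particular $\mathfrak u(n)^*=\mathfrak{su}(n)^*\times\R$ and
its unit sphere are admissible.
\end{example}

\section{Linear models}\label{sec.models}

Let $G$ be a compact Lie group with Lie algebra $\g$, and fix an invariant inner
product on $\g^*$. Let $P\to S$ be a principal $G$-bundle with $P$ compact and
connected, and let $D\subset\g^*$ be an open ball centred at the origin. The
manifold
\[
N=(P\times D)/G
\]
carries the Lie algebroid $(TP\times D)/G$, whose sections are the invariant
vector fields on $P\times D$ tangent to $P$.

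\begin{definition}
A \emph{linear model} is a Poisson structure $\varpi$ on $N$ together with an
isomorphism $T^*N\cong(TP\times D)/G$ of Lie algebroids over $N$. It is
\emph{acyclic} if $H^2(P,\R)=0$.
\end{definition}

\begin{theorem}[{\cite[Theorem~1(a) and Section~1.2]{Mrig}}]\label{thm.normalform}
Let $S$ be a compact leaf of a Poisson manifold. Assume that $A_S\cong TP/G$ for
a principal $G$-bundle $P\to S$ with $P$ compact, connected and $H^2(P,\R)=0$.
Then a neighbourhood of $S$ is Poisson diffeomorphic to a linear model
$(P\times D)/G$, with $S$ corresponding to $(P\times\{0\})/G$.
\end{theorem}

The leaves of a linear model are the images of the maps
\[
q_\xi\colon P\to N,\qquad q_\xi(y)=[y,\xi],\qquad \xi\in D,
\]
i.e., the fibres of the proper map $N\to D/G$. For $x,x'\in N$ we denote by
$\dist(x,x')$ the distance between the corresponding $G$-orbits in $\g^*$. It is
a locally Lipschitz pseudodistance, which vanishes exactly when $x$ and $x'$ lie
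on the same leaf.

Fix $R$ smaller than the radius of $D$. For $s\le R$ we set
\[
N_s=\{[y,\xi]\mid |\xi|<s\},\qquad \Nb_s=\{[y,\xi]\mid|\xi|\le s\}.
\]
We write $\|\cdot\|_{m,s}$ for the $C^m$ norm of a tensor on $\Nb_s$, computed
with a fixed Riemannian metric on $N$.

\begin{lemma}\label{lem.homotopy}
In an acyclic linear model there are linear operators
$h\colon\X^{k}\to\X^{k-1}$, acting on multivector fields over $N$ and over every
$\Nb_s$, such that:
\begin{enumerate}
\item $Z=d_\varpi hZ+hd_\varpi Z$ for every bivector field $Z$;
\item if $Z$ vanishes at all points of a leaf, then so does $hZ$;
\item $\|hZ\|_{m,s}\le C_m\|Z\|_{m,s}$, with $C_m$ independent of $s\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is an explicit case of the Tame Vanishing Lemma of \cite{Mrig}. The Poisson
complex is the de Rham complex of the Lie algebroid $T^*N$. Thus a smooth bundle
isomorphism identifies it with the complex of $G$-invariant smooth families
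$(a_\xi)_{\xi\in D}$ of differential forms on $P$, with the differential of $P$.

Choose a $G$-invariant metric on $P$, with Green operator $\mathcal G$, and let
$h$ be $d^*\mathcal G$, applied to each $a_\xi$. Then (2) is clear, and (1) holds
because $P$ has no harmonic $2$-forms. For $\dim P<p<\infty$ the operator
$d^*\mathcal G$ is bounded from $W^{m,p}$ to $W^{m+1,p}\subset C^m$. So it is
bounded on $C^m$ forms. It commutes with derivatives in $\xi$, and (3) follows.
\end{proof}

\section{A relative rigidity theorem}\label{sec.rigidity}

In this section $(N,\varpi)$ is an acyclic linear model and $0<r<R$ are fixed.
Convergence always means uniform convergence with all derivatives.

\begin{theorem}\label{thm.rigidity}
Let $Q\subset\Nb_R$ be a compact saturated subset, possibly empty. Let $\tau_n$
be Poisson structures on $\Nb_R$ which converge to $\varpi$ and are equal to
$\varpi$ on a neighbourhood of $Q$ in $\Nb_R$ independent of $n$. Then, for
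large $n$, there are embeddings $\eta_n\colon\Nb_r\to N_R$ such that:
\begin{enumerate}
\item $\eta_n^*\tau_n=\varpi$;
\item $\eta_n$ converges to the inclusion;
\item $\eta_n$ is the identity on a neighbourhood of $Q\cap\Nb_r$ in $\Nb_r$
independent of $n$.
\end{enumerate}
\end{theorem}

Without (3), and with $C^1$ convergence in (2), this is the rigidity statement
of \cite{Mrig}. Both refinements are needed in Section~\ref{sec.main}.

Below, all constants are independent of the radii, which range in $[r,R]$.
Dilations in $\xi$ identify the manifolds with boundary $\Nb_s$, with uniformly
bounded derivatives. Therefore the interpolation inequalities
\begin{equation}\label{eq.interpolation}
\|Z\|_{j,s}\le C_m\|Z\|_{0,s}^{1-j/m}\,\|Z\|_{m,s}^{j/m},\qquad 0\le j\le m,
\end{equation}
hold uniformly in $s$. We also use the standard tame estimate for flows
(\cite{Hamilton}, \cite[Section~3]{Mrig}). Let $X$ be a vector field with
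$\|X\|_{1,s}\le1$, whose flow $\phi_u$ carries $\Nb_{s'}$ into $\Nb_s$ for
$0\le u\le1$. Then, for every multivector field $Y$,
\begin{equation}\label{eq.flow}
\|\phi_u^*Y\|_{m,s'}\le C_m\bigl(\|Y\|_{m,s}+\|Y\|_{0,s}\|X\|_{m+1,s}\bigr).
\end{equation}

\begin{lemma}\label{lem.smoothing}
There is a constant $\lambda>0$ with the following property. For all large $t$,
setting $s^-=s-\lambda t^{-1/2}$, there are linear operators
$J_t\colon\X^1(\Nb_s)\to\X^1(\Nb_{s^-})$ such that
\[
\|J_tX\|_{m+j,s^-}\le C_{m,j}\,t^{j}\|X\|_{m,s},\qquad
\|X-J_tX\|_{m,s^-}\le C_{m,j}\,t^{-j}\|X\|_{m+j,s}.
\]
Moreover, $(J_tX)(x)$ depends only on the values of $X$ at the points $x'$ with
$\dist(x,x')\le\lambda t^{-1/2}$.
\end{lemma}

\begin{proof}
Let $e=\dim N$. Choose a real Schwartz function $\kappa$ on $\R^e$ whose Fourier
transform is $1$ near the origin, and a function $\chi$ supported in the unit
ball and equal to $1$ near the origin. The kernel
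\[
\kappa_t(y)=t^e\kappa(ty)\,\chi(t^{1/2}y)
\]
is supported in the ball of radius $t^{-1/2}$. Since $\kappa$ is rapidly
decreasing, we have
\[
\int|\partial^\alpha\kappa_t|\le C_\alpha t^{|\alpha|},\qquad
\int|y|^j|\kappa_t|\le C_jt^{-j},\qquad
\int y^\alpha\kappa_t=\delta_{\alpha,0}+O(t^{-\infty}).
\]
Take finitely many charts covering $\Nb_R$ and a subordinate partition of unity
$\{\chi_i\}$. Let $J_tX$ be the sum of the convolutions $\kappa_t*(\chi_iX)$,
computed in the charts. As $\dist$ is locally Lipschitz, for a suitable $\lambda$
this is defined on $\Nb_{s^-}$ and has the last property. The first inequality
follows by putting $j$ derivatives on the kernel. The second follows from
Taylor's formula on the ball of radius $t^{-1/2}$. Both estimates are local, so
the constants do not depend on $s$.
\end{proof}

\begin{lemma}\label{lem.step}
Let $t$ be large and let $\varpi+Z$ be a Poisson structure on $\Nb_s$, with
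$\varepsilon=\|Z\|_{0,s}\le t^{-8}$. Put $X=J_thZ$ and $s'=s-2\lambda t^{-1/2}$.
Then the time one flow $\phi$ of $X$ is defined on $\Nb_{s'}$, and
$Z'=\phi^*(\varpi+Z)-\varpi$ satisfies, for every $m\ge1$,
\[
\|Z'\|_{m,s'}\le C_m\,t\,\|Z\|_{m,s},\qquad
\|Z'\|_{0,s'}\le C_m\bigl(t^3\varepsilon^2+t^{1-m}\|Z\|_{m,s}\bigr).
\]
\end{lemma}

\begin{proof}
We omit the radii. By Lemmas~\ref{lem.homotopy} and~\ref{lem.smoothing},
\[
\|X\|_j\le C_jt^j\varepsilon,\qquad \|X\|_{m+1}\le C_mt\|Z\|_m .
\]
So, for large $t$, we have $\|X\|_1\le1$, and the flow $\phi_u$ changes $|\xi|$
by less than $\lambda t^{-1/2}$ in time one. Writing
$Z'=\phi^*Z+\int_0^1\phi_u^*L_X\varpi\,du$, we get the first inequality from
\eqref{eq.flow}.

For the second, Taylor's formula and Lemma~\ref{lem.homotopy}(1) give
\[
Z'=hd_\varpi Z+d_\varpi(hZ-J_thZ)
+\int_0^1\phi_u^*\bigl(L_XZ+(1-u)L_XL_X\varpi\bigr)\,du .
\]
By \eqref{eq.MC}, the first term has $C^0$ norm at most $C\varepsilon\|Z\|_1$.
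The second has norm at most $C_mt^{1-m}\|Z\|_m$. The third has norm at most
\[
C\bigl(\|X\|_1\|Z\|_1+\|X\|_1\|X\|_2\bigr)\le
C'\bigl(t\varepsilon\|Z\|_1+t^3\varepsilon^2\bigr).
\]
To conclude, note that $t\varepsilon\le1$ and that \eqref{eq.interpolation} gives
$\|Z\|_1\le C_m(t\varepsilon+t^{1-m}\|Z\|_m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.rigidity}]
Since $Q$ is compact and saturated, there is $\delta>0$ such that
$\tau_n=\varpi$ at the points of $\Nb_R$ with $\dist(x,Q)<2\delta$. Set
\[
t_{k+1}=t_k^{3/2},\qquad s_0=R,\qquad s_{k+1}=s_k-2\lambda t_k^{-1/2}.
\]
We choose $t_0\ge2$ so large that Lemma~\ref{lem.step} applies to every
$t\ge t_0$ and, with the constants $C_m$ of that lemma,
\[
t_0\ge 2C_{17},\qquad 2\lambda\sum_kt_k^{-1/2}<\min(R-r,\delta).
\]
Choose also constants $A_m$ with $C_m^k\le A_mt_k$ for all $k$.

Fix $n$ and let $Z_0=\tau_n-\varpi$. As long as
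$\varepsilon_k=\|Z_k\|_{0,s_k}\le t_k^{-8}$, Lemma~\ref{lem.step} with $t=t_k$
produces a vector field $X_k$, its time one flow $\phi_k$, and a Poisson
structure
\[
\varpi+Z_{k+1}=\phi_k^*(\varpi+Z_k)\quad\text{on }\Nb_{s_{k+1}} .
\]
Since $t_0\cdots t_{k-1}\le t_k^2$, the two inequalities of the lemma give
\begin{align}
\|Z_k\|_m&\le A_mt_k^3\,\|Z_0\|_m,\label{eq.high}\\
\varepsilon_{k+1}&\le C_{17}\bigl(t_k^{-13}+A_{17}\,t_k^{-13}\|Z_0\|_{17}\bigr).\notag
\end{align}
For large $n$ we have $\varepsilon_0\le t_0^{-8}$ and $A_{17}\|Z_0\|_{17}\le1$.
Then $\varepsilon_{k+1}\le t_k^{-12}=t_{k+1}^{-8}$, and the iteration never stops.

The exponent in \eqref{eq.high} does not depend on $m$. By
\eqref{eq.interpolation} we obtain, for every $m$,
\[
\|X_k\|_m+\|Z_k\|_m\le C'_m\,\varepsilon_k^{1/2}\|Z_k\|_{2m}^{1/2}
\le C''_m\,t_k^{-5/2}\,\|Z_0\|_{2m}^{1/2}.
\]
Thus $Z_k\to0$, and $\sum_k\|X_k\|_m$ is finite and tends to $0$ as $n\to\infty$.

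The map $\phi_0\circ\cdots\circ\phi_k$, restricted to $\Nb_r$, is obtained by
following the vector fields $X_k,\dots,X_0$ for time one each. By the variational
equations and Gronwall's inequality, its $C^m$ distance from the inclusion is
bounded, uniformly in $k$, by a quantity which tends to $0$ with
$\sum_k\|X_k\|_m$. Using this bound for $m+1$, we see that the $C^m$ distance
between two consecutive compositions is $O(\|X_k\|_m)$. So the compositions
converge to a smooth map $\eta_n$, and (2) holds. In particular $\eta_n$ is an
embedding for large $n$, and
$\eta_n^*\tau_n=\lim_k(\varpi+Z_k)=\varpi$.

It remains to follow the supports. Suppose that $Z_k$ vanishes where
$\dist(x,Q)<\delta_k$. This set is saturated, so $hZ_k$ vanishes on it. Then $X_k$
vanishes where $\dist(x,Q)<\delta_k-\lambda t_k^{-1/2}$. On this smaller set
$\phi_k$ is the identity and $Z_{k+1}=0$. Starting from $\delta_0=2\delta$, we
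conclude that $\eta_n$ is the identity where $\dist(x,Q)<\delta$.
\end{proof}

\section{Gauge extensions}\label{sec.extension}

Let $S$ be an admissible leaf of a Poisson manifold $(M,\pi)$. The algebroid
$A_S$ need not be integrable, and Theorem~\ref{thm.normalform} need not apply.
We correct this by adding a parameter for each class which is missing from the
image of $\var_S$.

Let $U$ be a tubular neighbourhood of $S$, with universal cover $\widetilde U$,
and let $\Gamma=\pi_1(S)$. Since $\Gamma$ is finite, we can choose a
$\Gamma$-invariant decomposition
\[
H^2(\widetilde U,\R)=H^2(\widetilde S,\R)=\operatorname{Im}(\var_S)\oplus W
\]
and a $\Gamma$-equivariant linear map $w\mapsto\beta_w$ from $W$ to the closed
$2$-forms on $\widetilde U$, with $[\beta_w]=w$. Consider the flat vector bundle
\[
p\colon E=(\widetilde U\times W)/\Gamma\longrightarrow U,
\]
with a flat metric. We identify $U$ with the zero section.

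\begin{definition}
The \emph{gauge extension} of a bivector field $\tau$ on $U$ is the bivector
field $\widehat\tau$ whose lift to $\widetilde U\times W$ is tangent to the
slices $\widetilde U\times\{w\}$ and equal to $\tau^{\beta_w}$ on them. It is
defined on the open neighbourhood of $U$ in $E$ where
$\Id+\beta_w^\flat\tau^\sharp$ is invertible.
\end{definition}

If $\tau$ is Poisson, then so is $\widehat\tau$, by \eqref{eq.courant}. The
linear coordinates $w_j$ of $W$ are local Casimirs, and $(U,\tau)$ is a Poisson
submanifold. The leaves of $\widehat\tau$ are locally of the form
$L\times\{w\}$, with $L$ a leaf of $\tau$. Since the forms $\beta_w$ are closed,
and not only closed on the leaves of $\pi$, all this holds for every Poisson
structure $\tau$.

\begin{proposition}\label{prop.extension}
The leaf $S$ has a neighbourhood in $(E,\widehat\pi)$ which is an acyclic linear
model $(P\times D)/G$. Moreover, either $P$ is simply connected, or
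$\pi_1(P)\cong\mathbb Z$ is generated by an orbit of a normal circle subgroup
$T\subset G$ which acts trivially on $D$.
\end{proposition}

\begin{proof}
We first compute the Lie algebroid of $S$ in $E$, working on the cover. If $f,g$
are functions on $\widetilde U$, then along $w=0$ we have
\[
[df,dg]_{\widehat\pi}=d\bigl(\pi^{\beta_w}(df,dg)\bigr)
=[df,dg]_\pi+\sum_j\rho(\beta_j)(df,dg)\,dw_j ,
\]
where $\beta_w=\sum w_j\beta_j$. Here
$\rho(\beta_j)(df,dg)=\beta_j(\pi^\sharp df,\pi^\sharp dg)$, and the sections
$dw_j$ are central. So over $\widetilde S$ the new algebroid is the central
extension of the old one by $W^*$, with cocycle the pull-back of $\beta$ by the
anchor. This cocycle vanishes on the isotropy. Hence the new isotropy Lie algebra
is the direct sum of the old one and $W^*$. It is compact, with centre
$\widehat\z=\z\oplus W^*$, and the new variation is
\[
\z^*\oplus W\to H^2(\widetilde S,\R),\qquad (\zeta,w)\mapsto\var_S(\zeta)\pm w .
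\]
This map is surjective, and its kernel has dimension at most one.

We apply Theorem~\ref{thm.monodromy} to $\widehat\pi$. The group $\pi_2(S)$ is
finitely generated, and $\pi_2(S)\otimes\R\to\widehat\z$ is injective, with image
a subspace $\mathfrak t$ of codimension at most one. Since the centre of $H$ is
finite, $\partial$ has finite kernel and its image is discrete and cocompact in
$H\times\mathfrak t$. We thus obtain a simply connected principal $G_1$-bundle
$P_1$ with $\pi_2(P_1)$ finite.

The group $G_1$ acts on $\widehat\z$ through the finite group $\Gamma$, and it
preserves $\mathfrak t$. Let $\ell$ be an invariant complement. The identity
component of $G_1$ is the product of $\ell$ and the compact group
$(H\times\mathfrak t)/\operatorname{Im}\partial$. As $\dim\ell\le1$, the group
$\Gamma$ acts on $\ell$ by signs. So any lattice $\Lambda\subset\ell$ is a
discrete normal subgroup of $G_1$. Put
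\[
G=G_1/\Lambda,\qquad P=P_1/\Lambda,\qquad T=\ell/\Lambda .
\]
Then $P$ is a compact connected principal $G$-bundle with the same Atiyah
algebroid as $P_1$. Its fundamental group is $\Lambda$, which is generated by an
orbit of $T$, and $T$ is central in the identity component of $G$. Finally,
$\pi_2(P)$ is finite and $H_2(\Lambda,\mathbb Z)=0$. Hopf's exact sequence
\[
\pi_2(P)\to H_2(P,\mathbb Z)\to H_2(\Lambda,\mathbb Z)\to0
\]
gives $H^2(P,\R)=0$, and Theorem~\ref{thm.normalform} applies.
\end{proof}

\begin{remark}\label{rem.partition}
Let $N\subset E$ be the neighbourhood of Proposition~\ref{prop.extension}. Its
leaves are compact, so $U\cap N_s$ is a saturated open subset of $M$, and
$U\cap\Nb_s$ is compact and saturated. The functions of $|\xi|^2$ with compact
support in $N$ restrict to $U\cap N$ and extend by zero to Casimirs of $M$.
Hence, if $M$ is compact and admissible, it is covered by finitely many sets of
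the form $U\cap N$ which admit a subordinate partition of unity by Casimirs.
\end{remark}

\section{Infinitesimal deformations and periods}\label{sec.infinitesimal}

Throughout this section $(M,\pi)$ is a compact admissible Poisson manifold.

\begin{proposition}\label{prop.cocycles}
Every bivector field $Z$ with $d_\pi Z=0$ can be written as
$Z=L_X\pi+\rho(B)$, with $X$ a vector field and $B$ a leafwise closed $2$-form.
\end{proposition}

\begin{proof}
If $\chi$ is a Casimir, then $L_{\chi X}\pi=\chi L_X\pi$ and
$\rho(\chi B)=\chi\rho(B)$. By Remark~\ref{rem.partition} it is therefore enough
to work on $U\cap N$.

Let $\widehat Z$ be the derivative at $t=0$ of the gauge extension of $\pi+tZ$.
It restricts to $Z$ on $U$, and $d_{\widehat\pi}\widehat Z=0$ by
\eqref{eq.courant}. By Lemma~\ref{lem.homotopy} there is a vector field
$\widehat X$ on $N$ with $\widehat Z=L_{\widehat X}\widehat\pi$. Since $w_j$ is a
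local Casimir and $\widehat Z$ is tangent to the slices, for every function $f$
we have
\[
0=\widehat Z(dw_j,df)=-\widehat\pi\bigl(d(\widehat Xw_j),df\bigr).
\]
So the functions $\widehat Xw_j$ are local Casimirs.

Along $U$, write $\widehat X=X+c$, with $X$ tangent to $U$ and $c$ a section of
$E$. We have just seen that $c$ is locally constant along the leaves. Hence the
$2$-form $\beta_c$, whose value at $x$ is the value of $\beta_{c(x)}$, is
leafwise closed. It is well defined on $U\cap N$ because $\beta$ is equivariant.
Evaluating $\widehat Z=L_{\widehat X}\widehat\pi$ along $U$ on functions pulled
back from $U$, we get $Z=L_X\pi+\rho(\beta_c)$.
\end{proof}

\begin{theorem}\label{thm.unobstructed}
Let $\tau_t=\pi+tZ_1+\dots+t^lZ_l$ satisfy $[\tau_t,\tau_t]\equiv0$ modulo
$t^{l+1}$. Then there are smooth paths of diffeomorphisms $\varphi_t$ and of
leafwise closed forms $B_t$, with $\varphi_0=\Id$ and $B_0=0$, such that
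$\varphi_t^*\pi^{B_t}\equiv\tau_t$ modulo $t^{l+1}$.
\end{theorem}

\begin{proof}
Assume that the congruence holds modulo $t^k$, with $1\le k\le l$, and let $Z$ be
the coefficient of $t^k$ in $\tau_t-\varphi_t^*\pi^{B_t}$. Both paths are Poisson
modulo $t^{k+1}$, so $d_\pi Z=0$. Write $Z=L_X\pi+\rho(B)$ as in
Proposition~\ref{prop.cocycles}. If we add $t^kB$ to $B_t$ and compose
$\varphi_t$ with the flow of $X$ at time $t^k$, the congruence holds modulo
$t^{k+1}$.
\end{proof}

Since $\varphi_t^*\pi^{B_t}$ is a Poisson structure for small $t$, this proves
Theorem~B.

\begin{remark}
On any Poisson manifold, the classes coming from $H^2(M,\R)$ are formally
unobstructed. In homotopical terms, the de Rham complex with the Koszul bracket
is quasi-isomorphic to an abelian differential graded Lie algebra \cite{FM}.
These classes span only a finite dimensional subspace of $H^2_\pi(M)$.
Proposition~\ref{prop.cocycles} says that the same construction gives all of
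$H^2_\pi(M)$ once it is localized near the leaves and Casimir coefficients are
allowed.
\end{remark}

\begin{theorem}\label{thm.periods}
Let $B_0,B_1$ be leafwise closed $2$-forms such that $\pi^{B_t}$ is defined for
all the forms $B_t=(1-t)B_0+tB_1$, $0\le t\le1$. Then $\pi^{B_0}$ and $\pi^{B_1}$
are related by an isotopy preserving every leaf if and only if $B_1-B_0$ is
exact on every leaf.
\end{theorem}

\begin{proof}
The condition is necessary, because an isotopy of a leaf acts trivially on its
cohomology. Conversely, assume that $B=B_1-B_0$ is exact on every leaf. We claim
that the primitives $\alpha_L$ of $B$ on the leaves $L$ can be chosen in such a
way that the vector fields $\pi^\sharp\alpha_L$ form a smooth vector field $Y$
on $M$.

By Remark~\ref{rem.partition} it is enough to prove the claim on $U\cap N$, and
hence for the form $p^*B$ on $(N,\widehat\pi)$. This form is also exact on every
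leaf. As in Lemma~\ref{lem.homotopy}, the forms
\[
a_\xi=d^*\mathcal G\,(q_\xi^*p^*B)\in\Omega^1(P),\qquad \xi\in D,
\]
are a smooth invariant family of primitives of $q_\xi^*p^*B$. Let $\gamma$ be any
primitive of $p^*B$ on the leaf $q_\xi(P)=P/G_\xi$. Then $a_\xi-q_\xi^*\gamma$ is
closed, and we denote by $b_\xi$ the harmonic form in its class.

If $P$ is simply connected, then $b_\xi=0$. Otherwise $b_\xi$ is determined by
its period on an orbit of $T$. This period equals the integral of $a_\xi$,
because $q_\xi$ is constant on the orbits of $T$. In both cases $b_\xi$ does not
depend on $\gamma$, and the family $(b_\xi)$ is smooth and invariant. The form
$a_\xi-b_\xi-q_\xi^*\gamma$ is exact and $G_\xi$-invariant, so it is the
differential of a $G_\xi$-invariant function. Therefore
$a_\xi-b_\xi=q_\xi^*\alpha_L$ for a primitive $\alpha_L$ of $p^*B$ on the leaf.
The smooth invariant family $(a_\xi-b_\xi)$ corresponds to a smooth vector field
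on $N$, which is $-\widehat\pi^\sharp\alpha_L$ on each leaf. This proves the
claim.

Now the vector fields
\[
Y_t=-(\Id+\pi^\sharp B_t^\flat)^{-1}Y
\]
are smooth, and on each leaf they are equal to $-(\pi^{B_t})^\sharp\alpha_L$.
They are thus the Moser vector fields of the paths of symplectic forms
$\omega+B_t$. Their flow preserves every leaf and carries $\pi^{B_0}$ to
$\pi^{B_1}$.
\end{proof}

\section{Proof of the main theorem}\label{sec.main}

The next statement, together with Theorem~\ref{thm.periods}, is Theorem~A. Since
the $C^\infty$ topology is metrizable, we may state it for sequences.

\begin{theorem}\label{thm.main}
Let $(M,\pi)$ be a compact admissible Poisson manifold and let $\pi_n$ be Poisson
structures converging to $\pi$. Then, for large $n$, there are diffeomorphisms
$\varphi_n\to\Id$ and leafwise closed $2$-forms $B_n\to0$ such that
$\varphi_n^*\pi_n=\pi^{B_n}$.
\end{theorem}

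\begin{proof}
For every leaf, choose $U$, $E$ and $N$ as in Proposition~\ref{prop.extension}.
After rescaling the inner product, we may assume that the ball $D$ has radius
greater than $6$. Finitely many of the compact saturated sets $U\cap\Nb_1$ cover
$M$. We treat them one at a time, and at each step we replace $\pi_n$ by its
pull-back under diffeomorphisms converging to the identity.

Thus, let $K\subset M$ be compact and saturated, and assume that there are
leafwise closed forms $B_n\to0$ on $M$ such that $\pi_n$ is equal to
\[
\sigma_n=\pi^{B_n}
\]
on a neighbourhood of $K$. At the first step $K=\emptyset$ and $B_n=0$. We have
to achieve the same property for $K\cup(U\cap\Nb_1)$. In what follows, $n$ is
large and all neighbourhoods are independent of $n$.

We first compare the gauge extensions $\widehat\sigma_n$ and $\widehat\pi_n$.
Both are defined on $\Nb_6$ and converge to $\widehat\pi$. They agree near
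\[
Q=p^{-1}(K)\cap\Nb_5 .
\]
This set is compact, and it is saturated because $p$ maps leaves into leaves.
Theorem~\ref{thm.rigidity}, applied with the empty set, gives embeddings
$\theta_n\colon\Nb_5\to N_6$ converging to the inclusion, with
$\theta_n^*\widehat\sigma_n=\widehat\pi$. The Poisson structures
$\theta_n^*\widehat\pi_n$ converge to $\widehat\pi$ and are equal to it near $Q$.
A second application of Theorem~\ref{thm.rigidity} gives embeddings
$\eta_n\colon\Nb_4\to N_5$ with
$\eta_n^*\theta_n^*\widehat\pi_n=\widehat\pi$. They converge to the inclusion and
are the identity near $Q\cap\Nb_4$. Since $\theta_n(N_4)\supset\Nb_3$, we can set
\[
\Psi_n=\theta_n\circ\eta_n\circ\theta_n^{-1}\colon
(\Nb_3,\widehat\sigma_n)\longrightarrow(N_6,\widehat\pi_n).
\]
These are Poisson embeddings. They converge to the inclusion and are the identity
near $p^{-1}(K)\cap\Nb_3$.

Next, we return to the zero section. Let $V=U\cap N_2$ and choose $\epsilon>0$
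such that the closed $\epsilon$-disc bundle of $E$ over $\overline V$ is contained
in $N_3$. By the implicit function theorem, for every $x\in\overline V$ there is a
unique $c_n(x)\in E_x$ with
\[
|c_n(x)|\le\epsilon,\qquad \Psi_n(c_n(x))\in U .
\]
The sections $c_n$ are smooth and converge to zero. Locally, the graph of $c_n$
is the common zero set of the functions $w_j\circ\Psi_n$, which are Casimirs of
$\widehat\sigma_n$. The leaves of $\widehat\sigma_n$ are locally of the form
$L\times\{w\}$, where $L$ is a leaf of $\sigma_n$, that is, of $\pi$. Therefore
$c_n$ is locally constant along the leaves of $\pi$.

It follows that the $2$-form $\beta_{c_n}$ on $V$, defined as in the proof of
Proposition~\ref{prop.cocycles}, is leafwise closed. It also follows that $c_n$
is a Poisson map from $(V,\sigma_n^{\beta_{c_n}})$ to $(E,\widehat\sigma_n)$.
Hence
\[
f_n=\Psi_n\circ c_n\colon\bigl(V,\pi^{B_n+\beta_{c_n}}\bigr)\longrightarrow(U,\pi_n)
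\]
is a Poisson map, and $f_n$ converges to the inclusion. By the uniqueness of
$c_n(x)$, near $K\cap\overline V$ we have $c_n=0$ and $f_n=\Id$.

Finally, we extend these data to $M$. Take a Casimir $\chi$ with compact support
in $V$ and equal to $1$ near $U\cap\Nb_1$. Using the exponential map of a
Riemannian metric on $M$, put
\[
\psi_n(x)=\exp_x\bigl(\chi(x)\exp_x^{-1}f_n(x)\bigr),\qquad
B_n'=B_n+\chi\beta_{c_n},
\]
with $\psi_n=\Id$ outside $V$. The maps $\psi_n$ converge to the identity, so they
are diffeomorphisms of $M$. The forms $B'_n$ are leafwise closed and converge to
zero. Near $U\cap\Nb_1$ we have $\psi_n=f_n$ and $B_n'=B_n+\beta_{c_n}$. Near $K$
we have $\psi_n=\Id$ and $B'_n=B_n$. Therefore
\[
\psi_n^*\pi_n=\pi^{B_n'}
\]
on a neighbourhood of $K\cup(U\cap\Nb_1)$. As $\psi_n^*\pi_n$ still converges to
$\pi$ with all derivatives, the induction can continue.
\end{proof}

\begin{corollary}
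Let $(M,\pi)$ be a compact admissible Poisson manifold and $\pi'$ a Poisson
structure sufficiently close to $\pi$. Then a diffeomorphism close to the
identity carries the symplectic foliation of $\pi$ to that of $\pi'$. Moreover,
$\pi$ and $\pi'$ are joined by a smooth path of Poisson structures which stays
close to $\pi$.
\end{corollary}

\begin{proof}
Write $\pi'=\varphi_*\pi^B$. The structures $\pi$ and $\pi^B$ have the same
leaves. For the path, take $(\varphi_t)_*\pi^{tB}$, where
$\varphi_t(x)=\exp_x(t\exp_x^{-1}\varphi(x))$.
\end{proof}

We can now prove Theorem~C.

\begin{theorem}\label{thm.embedded}
Let $G$ be a compact connected semisimple Lie group with Lie algebra $\g$, and let
$(M,\pi)$ be a compact Poisson submanifold of $\g^*$. For every Poisson structure
$\pi'$ on $M$ sufficiently close to $\pi$, there is a $G$-equivariant embedding
$F\colon M\to\g^*$, close to the inclusion, such that $(M,\pi')$ is isomorphic to
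the Poisson submanifold $F(M)$.
\end{theorem}

\begin{proof}
The submanifold $M$ is $G$-invariant, and it is admissible by
Examples~\ref{ex.linear} and~\ref{ex.sub}. By Theorem~\ref{thm.main} we may assume
that $\pi'=\pi^B$, with $B$ small and leafwise closed. The average of $B$ over $G$
is again small and leafwise closed. It is cohomologous to $B$ on every orbit,
since $G$ is connected. By Theorem~\ref{thm.periods} we may therefore assume that
$B$ is invariant.

Denote by $u_M$ the vector field of $u\in\g$. The symplectic forms of the orbits
are given by $\omega_x(u_M,v_M)=\pm\langle x,[u,v]\rangle$, where the sign depends
only on conventions. Since $B$ is invariant and closed on the orbit of $x$, the
bilinear form $(u,v)\mapsto B_x(u_M,v_M)$ is a $2$-cocycle of $\g$. By Whitehead's
lemmas there is a unique $b(x)\in\g^*$ with
\[
B_x(u_M,v_M)=\pm\langle b(x),[u,v]\rangle,
\]
with the same sign. The element $b(x)$ depends linearly on the cocycle, so the map
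$b$ is smooth, equivariant and small. Then $F(x)=x+b(x)$ is an equivariant
embedding. It maps each orbit diffeomorphically onto an orbit, and it pulls back
the symplectic form to $\omega+B$. Thus $F$ is a Poisson embedding of
$(M,\pi^B)$.
\end{proof}

\begin{corollary}\label{cor.spheres}
Let $\g_1,\dots,\g_k$ be compact semisimple Lie algebras, and let
$(\mathbb S_i,\pi_i)$ be the unit sphere of $\g_i^*$ for an invariant inner
product. Every Poisson structure on
$M=\mathbb S_1\times\dots\times\mathbb S_k$ sufficiently close to
$\pi_1+\dots+\pi_k$ is isomorphic to
\[
f_1\pi_1+\dots+f_k\pi_k
\]
for some positive Casimirs $f_1,\dots,f_k$ of $M$.
\end{corollary}

\begin{proof}
An invariant submanifold of $\bigoplus\g_i^*$ close to $M$ is the image of a map
\[
x=(x_1,\dots,x_k)\longmapsto\bigl(x_1/f_1(x),\dots,x_k/f_k(x)\bigr),
\]
where the $f_i$ are positive invariant functions. This map is a Poisson embedding
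of $(M,\sum f_i\pi_i)$, and the result follows from Theorem~\ref{thm.embedded}.
\end{proof}

For $k=1$, Corollary~\ref{cor.spheres} is the theorem of \Marcut\
\cite[Theorem~1(a)]{Msphere}.

\begin{remark}
The bound on the defect cannot be raised in Theorem~A. For the zero Poisson
structure on the torus $\mathbb T^d$, the leaves are points, the isotropy is
abelian and the defect is $d$. If $d=2$, there are symplectic Poisson structures
arbitrarily close to it. If $d=3$, Theorem~B fails as well, since every bivector
field $Z$ with $[Z,Z]\neq0$ is an obstructed first order deformation. Nor can the
condition on $\pi_1(S)$ be dropped from Theorem~A: the structure
$\partial_x\wedge\partial_y$ on $\mathbb T^3$ satisfies all the other conditions,
and it is a limit of constant structures with dense leaves.
\end{remark}

\end{document}
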